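# The cutoff profile of lattice Glauber dynamics: Potts models up to criticality and all strongly mixing spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the ferromagnetic Potts model on the torus $(\mathbb Z/n\mathbb Z)^d$ has cutoff with a bounded window for every $q\ge2$, $d\ge2$ and $\beta<\beta_c$. We also determine its limit profile, which is the Gaussian profile of the hypercube. The same holds for nearest-neighbour spin systems with strong spatial mixing, including proper $6$-colourings of $\mathbb Z^2$. The dynamics need not be monotone.

## 1. Introduction

### Setting

Fix $d\ge2$, a finite spin set $S$ with $|S|\ge2$, and weights $w(s)>0$ and $w(s,s')=w(s',s)\ge0$. The Gibbs measure on a finite graph, possibly with a boundary condition, is
$$\pi(\sigma)\propto\prod_v w(\sigma_v)\prod_{uv}w(\sigma_u,\sigma_v).$$
A pattern is *admissible* if none of the edge factors it determines vanishes. We make two mild assumptions.

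- **(H1)** For any $s_1,\dots,s_{2d}\in S$ there is $s$ with $w(s,s_i)>0$ for all $i$.
- **(H2)** Single-site changes connect the admissible configurations of every large torus, and of every box with an admissible boundary condition.

Both hold for positive weights, for the hard-core model, and for colourings with $q\ge 2d+2$ colours. We treat two cases.

- **(A)** The Potts model: $S=\{1,\dots,q\}$, $w(s)=1$ and $w(s,s')=e^{\beta\mathbf 1\{s=s'\}}$, with $0<\beta<\beta_c(q,d)$.
- **(B)** Strong spatial mixing on cubes: there is $K$ such that, for every cube $\Lambda$, every $U\subset\Lambda$, and any two admissible boundary conditions differing on a set $\Sigma$, the two marginals on $U$ are within $K|\Lambda|^Ke^{-\operatorname{dist}(U,\Sigma)/K}$ in total variation.

Let $P_t$ be the heat-bath or Metropolis single-site dynamics, with a rate-one clock at each site. Write $\|\cdot\|$ for total variation and put
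$$\Delta_n(t)=\max_x\|P_t(x,\cdot)-\pi\|,\qquad t_x(\varepsilon)=\inf\{t:\|P_t(x,\cdot)-\pi\|\le\varepsilon\},$$
and $t_{\rm mix}(\varepsilon)=\max_xt_x(\varepsilon)$. In both cases there is a unique Gibbs measure $\pi^\infty$ on $\mathbb Z^d$. Let $\lambda$ be the spectral gap of the infinite-volume dynamics $P_t^\infty$ in $L^2(\pi^\infty)$.

### Results

**Theorem 1.** In cases (A) and (B), $0<\lambda<\infty$. On the torus $(\mathbb Z/n\mathbb Z)^d$ there are times $t_n=\big(\frac d{2\lambda}+o(1)\big)\log n$ such that
$$\lim_{n\to\infty}\Delta_n(t_n+s)=\operatorname{erf}\Big(\frac{e^{-\lambda s}}{\sqrt8}\Big)\qquad\text{for every }s\in\mathbb R.$$

**Theorem 2.** Consider the torus or the cube $\{1,\dots,n\}^d$. On the cube, take the free boundary condition in case (A) and any admissible one in case (B). There is $C$ such that, for every $\varepsilon\in(0,\frac12)$, all large $n$ and every initial state $x$,
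$$t_x(\varepsilon)\le\max\{t_x(1-\varepsilon),\,C\log\log n\}+C\log(1/\varepsilon).$$
Also $t_{\rm mix}(1-\varepsilon)\ge(\frac d{2\lambda}-o(1))\log n$. Hence there is cutoff with a bounded window.

### Previous work

For the Ising model, Lubetzky and Sly proved cutoff at $\frac d{2\lambda}\log n$ under strong spatial mixing [LS1]. They later obtained a bounded window for all $\beta<\beta_c$ [LS3]. Both proofs use monotonicity.

For non-monotone systems, [LS2] gives an $O(\log\log n)$ window, assuming a grand coupling of the single-site dynamics that coalesces exponentially fast. This is verified there at sufficiently high temperature. The curvature methods of Salez [Sa] and Pedrotti–Salez [PS] need no monotonicity, and [PS] gives a bounded window under uniformly positive curvature. Sly and Yang [SY] recently obtained a bounded window and its location for the Potts model at sufficiently small $\beta$.

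For $q,d\ge3$ and all $\beta<\beta_c$, even fast relaxation is recent. Blanca, Gheissari, Park and Zhang [BGPZ] bounded the relaxation time by $n^{o(1)}$ and left $O(\log n)$ mixing open. Yin and Khemani [YK] proved a uniform spectral gap.

The new conclusions are as follows.

1. Potts cutoff holds in the whole high-temperature phase, in every dimension.
2. Strong spatial mixing suffices for cutoff, with no coupling or curvature assumption on the single-site chain.
3. The limit profile is that of the hypercube [DGM]. To my knowledge this is new even for the Ising model at small $\beta>0$.

### Method

The key idea comes from Spinka's work on finitary codings [Sp]. He couples heat-bath *block* updates so that new disagreements stay close to boundary disagreements, which makes the disagreement set contract. For the Potts model he couples all boundary conditions below one wired random-cluster configuration.

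Cutoff does not transfer from block dynamics to single-site dynamics by comparison. We instead apply a contracting block circuit to the *law* of the single-site chain, to erase its memory outside a chosen set. We show that erasing a random set removes entropy at most a constant factor faster than the dynamics does. This reduces the problem to product measures.

The reduction to a product, and the use of hypercontractivity on small sets, follow the strategy of [LS1]. The entropy interpolation replaces the coupling used there.

### Conventions and standard inputs

Distances are in $\ell^\infty$, and $A^r$ is the set of vertices within distance $r$ of $A$. The marginal of $\alpha$ on $A$ is $\alpha_A$. Constants $C,c>0$ depend only on the model. A *density* is a probability density with respect to $\pi$.

We write $H(\alpha)=\operatorname{Ent}_\pi(d\alpha/d\pi)$ for relative entropy, and $H(\alpha_A)$ for entropy relative to $\pi_A$. The symbols $\operatorname{Var}_A$ and $\operatorname{Ent}_A$ are conditional on the spins outside $A$. Put
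$$\mathcal E_A(f)=\sum_{v\in A}\pi[\operatorname{Var}_vf].$$
On the whole vertex set $V$, this is comparable to the Dirichlet form of the dynamics.

By (H1), the outer boundary of an admissible pattern $y$ on $A$ can be filled in greedily, whatever lies beyond it. Hence
$$\pi(\sigma_A=y)\ge e^{-C|A|}.\tag{1}$$

In case (A), put $p=1-e^{-\beta}$. The Edwards–Sokal measure $\rho$ on pairs $(\sigma,\eta)$ is obtained from $\sigma\sim\pi$ by opening each monochromatic edge independently with probability $p$. We use the standard comparison inequalities for random-cluster measures [G]. We also use the theorem of Duminil-Copin, Raoufi and Tassion [DRT]: for $\beta<\beta_c$, the wired measure on $\Lambda_r=[-r,r]^d$ satisfies
$$\phi^1_{\Lambda_r}(0\leftrightarrow\partial\Lambda_r)\le Ce^{-cr}.\tag{2}$$

Both cases satisfy weak mixing:

**(W)** Under any admissible boundary condition on $\Lambda_r$, the marginal on $\Lambda_{r/2}$ is within $Ce^{-cr}$ of that of $\pi^\infty$.

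This is immediate in case (B). In case (A) it follows from (2); see [Sp, §1.1.2].

## 2. A contracting block circuit

Let $L$ be a large constant. In Sections 2 and 3 the ambient graph is a large torus, or a box with all sides at least $4L$. In case (B), $V$ is the whole ambient graph, with any admissible boundary condition. In case (A), $V$ is **any subset** of it, and $\pi$ is the free Potts measure on the induced graph.

Partition the ambient graph into boxes with sides in $[L,2L]$, called *cells*. Split the cells into $m=m(d)$ classes so that cells in the same class are more than $30L$ apart. Each cell $Z$ has a *gate*, which resamples some variables from their conditional law given all the others.

- In case (B), the gate resamples the spins in a cube $\Lambda_Z$ of side $4L$ with $Z^L\subset\Lambda_Z\subset V$.
- In case (A), the gate resamples under $\rho$ the spins in $Z^{10L}$ together with the set $F_Z$ of edges having both ends in $Z^L$.

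A gate reads and writes only inside $Z^{11L}$, which has diameter at most $24L$.

Let $\mathcal Z$ be a set of cells. A *layer* applies the gates of $\mathcal Z$ in one class, and a *sweep* applies the $m$ layers in order. Let $T_{\mathcal Z}$ be the Markov kernel on spin configurations that performs two sweeps. In case (A) it first draws $\eta$ given $\sigma$, and it discards $\eta$ at the end.

Then $T_{\mathcal Z}$ preserves $\pi$, and $T_\varnothing$ is the identity. The adjoint $T_{\mathcal Z}^*$ applies the layers in reverse order. Both have *range* $R=100mL$: the output at $v$ depends only on the input, the independent local randomness and the set $\mathcal Z$ within distance $R$ of $v$. Put $M=(2R+1)^d$.

**Proposition 3.** If $L$ is large, the following holds. For two inputs differing on a set $D$, the outputs of $T_{\mathcal Z}$ can be coupled so that their disagreement set $D'$ always lies in $D^R$, and
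$$\mathbb P(u\in D')\le\frac1{4M^2}$$
whenever all cells within distance $R$ of $u$ belong to $\mathcal Z$.

*Proof.* Run two copies. Let $\mathcal D$ be the current set of vertices at which the spins differ, together with the ends of edges that differ. Put $r=\lfloor(L-1)/m\rfloor$. For the gate at $Z$, let $\Sigma=\mathcal D\setminus Z^{L-1}$, evaluated just before the gate. We will couple the gates so that:

1. If $\mathcal D$ misses $Z^{11L}$, the gate creates no disagreement.
2. Suppose all cells within $11L$ of $Z$ are in $\mathcal Z$. Then in the second sweep the gate is *good* with probability at least $1-CL^Ce^{-cL}$. Here good means that afterwards $\mathcal D\cap Z^{11L}\subset\Sigma^r$.

The constants in property 2 do not depend on $L$.

*These properties suffice.* Property 1 gives $D'\subset D^R$. Let $\mathcal D_j$ be the disagreement set after $j$ layers of the second sweep. At most $m$ cells lie within $12L$ of $u$. Suppose that their gates are all good, but $u\in\mathcal D_m$.

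Put $u_m=u$ and define $u_{j-1}\in\mathcal D_{j-1}$ recursively. If $u_j\in Z^{11L}$ for a gate $Z$ of layer $j$, use goodness to choose $u_{j-1}\notin Z^{L-1}$ within distance $r$ of $u_j$. Otherwise put $u_{j-1}=u_j$. All these points lie within $mr\le L-1$ of $u$. This gives a contradiction at the layer of the cell containing $u$. Hence $\mathbb P(u\in D')\le mCL^Ce^{-cL}$, which is at most $1/(4M^2)$ for large $L$.

*The coupling in case (B).* If the boundary conditions of $\Lambda_Z$ agree, use the same sample. Otherwise couple optimally on the vertices of $\Lambda_Z$ at distance more than $r$ from the boundary disagreements. Strong spatial mixing gives property 2.

*Case (A), step 1: a monotone edge measure.* Let $\phi_Z$ give an edge configuration $\eta$ the weight
$$\Big(\frac p{1-p}\Big)^{|\eta|}q^{\#\{\text{clusters contained in }Z^{10L}\}}.$$
Given the other edges, an edge $e$ is open with probability $\hat p=p/(p+q(1-p))<p$ if its ends lie in different clusters of $\eta\setminus e$, at least one of which is contained in $Z^{10L}$. Otherwise it is open with probability $p$. This rule is increasing in $\eta$. So $\phi_Z$ is monotone, and it satisfies the FKG inequality after conditioning on the states of any edges.

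Summing out the spins shows that the gate draws $\eta_{F_Z}$ from $\phi_Z$, conditioned on the other edges and on a decreasing event. The event is that no cluster joins two different spins outside $Z^{10L}$.

*Step 2: an upper process.* Start $\bar\eta$ with all edges open. At the gate $Z$, resample $\bar\eta_{F_Z}$ from $\phi_Z$ given the other edges of $\bar\eta$.

Let $\psi_Z$ be the measure on $\{0,1\}^{F_Z}$ defined like $\phi_Z$, but counting clusters contained in $Z^{L-1}$. This is a wired random-cluster measure. We claim that, once the gate at $Z$ has been applied, $\bar\eta_{F_Z}$ is stochastically dominated by $\psi_Z$ **at all later times**. The argument is in the spirit of censoring [PW].

Suppose $e\in F_Z\cap F_{Z'}$. Then $Z^L\subset (Z')^{10L}$. If the rule for $\psi_Z$ at $e$ gives $\hat p$, then one end of $e$ lies in a cluster inside $Z^{L-1}$ that misses the other end. So the rule for $\phi_{Z'}$ also gives $\hat p$.

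Condition on the new edges in $F_{Z'}\setminus F_Z$. By Holley's inequality, the action of the gate $Z'$ on $\bar\eta_{F_Z}$ is dominated by the $\psi_Z$-heat-bath update of $F_Z\cap F_{Z'}$. For $Z'=Z$ this establishes the domination. For other $Z'$ it preserves the domination, since that update is monotone and preserves $\psi_Z$. This proves the claim.

Under the hypothesis of property 2, the cell of every $v\in Z^{11L}$ was treated in the first sweep. So by the claim and (2), at any fixed stage of the second sweep,
$$\mathbb P(\text{some }v\in Z^{11L}\text{ is joined in }\bar\eta\text{ to distance }r\text{ from }v)\le CL^de^{-cr}.\tag{3}$$

*Step 3: the coupling.* Draw the initial edges of the two copies with common uniform variables. At the gate $Z$, reveal the edges of $F_Z$ one at a time in $\eta,\eta',\bar\eta$, using one common uniform variable per edge. Monotonicity and FKG keep $\eta,\eta'\le\bar\eta$.

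First reveal edges touching the currently known $\bar\eta$-cluster of $\Sigma$, until none remain. Call the resulting vertex set $\mathcal C$. Then reveal the other edges. Finally draw common independent uniform colours at the vertices. In each copy, give every cluster contained in $Z^{10L}$ the colour drawn at its first vertex, in a fixed order. The colours of the other clusters are forced.

Property 1 is clear. All edges leaving $\mathcal C$ are closed in both copies, and the variables outside $\mathcal C$ that are not resampled agree. The Edwards–Sokal weight factorizes across a closed cut. So the two conditional laws outside $\mathcal C$ coincide, and our coupling gives equal outputs there. Thus $\mathcal D\subset\mathcal C$ after the gate, and (3) gives property 2. ∎

Fix such an $L$ from now on.

## 3. Entropy inequalities

**Lemma 4.** Let $U$ be the union of the cells in $\mathcal Z$. Every density $h$ satisfies
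$$\operatorname{Ent}h-\operatorname{Ent}T_{\mathcal Z}^*h\le C\mathcal E_V(\sqrt h),\qquad\|h-T_{\mathcal Z}^*h\|_1^2\le C\mathcal E_{U^R}(\sqrt h).$$

*Proof.* In case (B), set $\rho=\pi$. Layer $j$ acts as a conditional expectation $\Pi_j$ under $\rho$. In case (A), add a last layer $\rho[\,\cdot\mid\sigma]$, whose gates resample single edges. Put $h_0=h$ and $h_j=\Pi_jh_{j-1}$. The last of these functions is $T_{\mathcal Z}^*h$.

The gates $G$ of one layer are conditionally independent, and their nonzero transition probabilities are bounded below. Tensorization of entropy therefore gives
$$\operatorname{Ent}h_{j-1}-\operatorname{Ent}h_j\le\sum_G\rho[\operatorname{Ent}_Gh_{j-1}]\le C\sum_G\rho\big[\operatorname{Var}_G\sqrt{h_{j-1}}\big].$$

Fix $G$. Let $\Lambda$ be the $R$-neighbourhood of its cell or edge, and put $h'=\pi[\sqrt h\mid\sigma_{V\setminus\Lambda}]^2$. A layer enlarges the region on which a function depends by at most $24L$. So $h'_{j-1}=\Pi_{j-1}\cdots\Pi_1h'$ does not depend on the variables of $G$. Conditional expectations contract Hellinger distance, so
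$$\rho\big[\operatorname{Var}_G\sqrt{h_{j-1}}\big]\le\big\|\sqrt{h_{j-1}}-\sqrt{h'_{j-1}}\big\|_2^2\le\|\sqrt h-\sqrt{h'}\|_2^2=\pi[\operatorname{Var}_\Lambda\sqrt h].$$
Since $\Lambda$ has bounded size, irreducibility bounds this by $C\mathcal E_\Lambda(\sqrt h)$.

Summing over gates and layers proves the first inequality. For $j\le2m$ the same bound and Pinsker's inequality give $\|h_j-h_{j-1}\|_1^2\le C\mathcal E_{U^R}(\sqrt h)$. The second inequality follows because $\|T_{\mathcal Z}^*h-h\|_1\le\|h_{2m}-h\|_1$. ∎

**Proposition 5 (uniform log-Sobolev inequality).** Every density $h$ satisfies $\operatorname{Ent}h\le C\mathcal E_V(\sqrt h)$.

Under strong spatial mixing such inequalities are classical [SZ, MO]. The point here is case (A). The variational argument below is that of Caputo, Münch and Salez [CMS].

*Proof.* Let $T$ use all cells. By Lemma 4 it suffices to show that
$$\Psi(h)=\operatorname{Ent}T^*h-\tfrac12\operatorname{Ent}h\le0.$$
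Let $h$ maximize $\Psi$ among densities.

First, $h>0$. Otherwise there are $y,y'$ differing at one site with $h(y)=0<h(y')$. Let $\mathcal N=\{T^*h=0\}$. Then $T(y',\mathcal N)=0$, so $T(y,\mathcal N)\le\frac14$ by Proposition 3. Mixing $h\pi$ with mass $\epsilon$ at $y$ changes $\Psi$ by
$$\big(T(y,\mathcal N)-\tfrac12\big)\epsilon\log\epsilon+O(\epsilon).$$
This is positive for small $\epsilon$, a contradiction.

Thus $h$ satisfies the Lagrange equation $\frac12\log h=T\log T^*h+\text{const}$. For the Hamming metric, Proposition 3 and the range of $T^*$ give
$$\operatorname{Lip}(Tf)\le\frac{\operatorname{Lip}f}{4M},\qquad\operatorname{Lip}(\log T^*h)\le M\operatorname{Lip}(\log h).$$
Hence $\frac12\operatorname{Lip}(\log h)\le\frac14\operatorname{Lip}(\log h)$. So $h\equiv1$ and $\max\Psi=0$. ∎

By [DS], Proposition 5 gives a uniform spectral gap, entropy decay and hypercontractivity. That is, for some constant $C_0$ and all $a\ge4$,
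$$H(\alpha P_t)\le e^{-ct}H(\alpha),\qquad\|P_t\|_{a/(a-1)\to a}\le1\quad\text{for }t\ge C_0\log a.\tag{4}$$
Let $h_{x,A}$ be the density of $\pi(\cdot\mid\sigma_A=x_A)$. If $|A|\le a$, then (1) gives $\|h_{x,A}\|_{a/(a-1)}\le\|h_{x,A}\|_\infty^{1/a}\le C$. Therefore
$$\|P_th_{x,A}\|_a\le C\qquad\text{whenever }|A|\le a\text{ and }t\ge C_0\log a.\tag{5}$$

We also need a local inequality. In case (A) we cannot control arbitrary boundary conditions, so we look for a free boundary nearby.

**Proposition 6.** Let $V$ be the torus or cube of side $n$. Let $Q\subset V$ be a box with sides in $[4L,n/4]$, and let $2\le r\le n/8$. There is a $[0,1]$-valued function $b_Q$ of the spins in $Q^{r+1}$, with $\pi(b_Q)\le C|Q|e^{-cr}$, such that every density $h$ satisfies
$$\pi[\operatorname{Ent}_Qh]\le C\mathcal E_{Q^r}(\sqrt h)+C|Q|\,\pi(hb_Q).$$

*Proof.* In case (B), apply Proposition 5 in $Q$ and take $b_Q=0$.

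In case (A), let $I$ be the union of the $\eta$-clusters contained in $Q^r$. Define two $\sigma$-fields:

- $\mathcal G$ is generated by $I$, the spins outside $I$, and the edges meeting $V\setminus I$.
- $\mathcal H$ is generated by the spins outside $Q$ and the edges not meeting $Q$.

Given $\mathcal G$, the spins in $I$ have the free Potts law on $I$. Given $\mathcal H$, the spins in $Q$ have law $\pi(\cdot\mid\sigma_{V\setminus Q})$.

Let $\mathcal A=\{Q^1\subset I\}$ and $b_Q=\rho(\mathcal A^c\mid\sigma)$. The bound on $\pi(b_Q)$ follows from (2). Clearly $\mathcal A\in\mathcal G$. Also $\mathcal A\in\mathcal H$, because a path leaving $Q^r$ can be cut at its last visit to $Q^1$.

On $\mathcal A$, the data generating $\mathcal G$ are determined by $\mathcal H$. So the chain rule for entropy gives
$$\rho[\mathbf 1_{\mathcal A}\operatorname{Ent}(h\mid\mathcal H)]\le\rho[\operatorname{Ent}(h\mid\mathcal G)].$$
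Let $\sigma^{v,s}$ be $\sigma$ with the spin at $v$ set to $s$. By Proposition 5 on $I$, the right side is at most
$$C\sum_{v\in Q^r}\sum_{s\in S}\pi\Big[\big(\sqrt{h(\sigma^{v,s})}-\sqrt{h(\sigma)}\big)^2\Big]\le C\mathcal E_{Q^r}(\sqrt h).$$
On $\mathcal A^c$, use the trivial bound $\operatorname{Ent}(h\mid\mathcal H)\le C|Q|\,\rho[h\mid\mathcal H]$. ∎

## 4. Erasure and product structure

From now on $V$ is as in Theorem 2. Put
$$N=n^d,\qquad k=\lceil\log^2n\rceil,\qquad\ell=\lceil\log^4n\rceil.$$
The times $s,t$ lie in $[0,\log^2n]$. The symbol $\delta_n$ denotes any quantity that is $O(n^{-j})$ for every $j$, uniformly in states, sets and times. We write $\alpha\approx\alpha'$ if $\|\alpha-\alpha'\|=\delta_n$.

By (1), relative entropies are at most $CN$. By (1) and the standard continuity bound for Shannon entropy, for measures on admissible patterns,
$$\alpha_A\approx\alpha'_A\quad\Longrightarrow\quad H(\alpha_A)=H(\alpha'_A)+\delta_n.\tag{6}$$

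**Locality.** Influence in the dynamics travels along sequences of clock rings at increasing times and at equal or adjacent sites. A sequence of length $j$ exists by time $t$ with probability at most $N((2d+1)t)^j/j!$. For $j=\lceil\log^3n\rceil$ this is $\delta_n$. Since $kR=o(\ell)$, we obtain the following principle.

> Outside an event of probability $\delta_n$ that depends only on the clocks, the output of $P_tT_{\mathcal Z}^kP_s$ at each site equals a function of the input, the randomness and $\mathcal Z$ within distance $\ell/2$ of that site. In particular, suppressing more distant updates does not change it.

Here kernels act on measures from left to right.

As a first consequence, if $\operatorname{dist}(A,A')\ge\ell$ and $y$ is admissible on $A'$, then
$$\pi(\sigma_A\in\cdot\mid\sigma_{A'}=y)\approx\pi_A.\tag{7}$$
To see this, start from the conditioned measure and run the dynamics for time $\log^2n$. With $A'$ frozen, the law is unchanged. Without freezing, it becomes $\approx\pi$ by (4). By locality the two runs agree on $A$ with probability $1-\delta_n$.

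Partition $V$ into a product grid of boxes with sides in $[\ell,2\ell]$, called *blocks*. We identify a set $J$ of blocks with its union. Define the *eraser*
$$E_J=T_{\mathcal Z}^k,\qquad\mathcal Z=\{\text{cells disjoint from }J\}.$$
It preserves $\pi$, and $E_V$ is the identity.

**Lemma 7.** Let $\alpha$ be any initial law, and put $\nu=\alpha E_JP_s$ and $W=J^{3\ell}$. Then $\nu\approx\nu_W\Gamma$, where the kernel $\Gamma$ extends a pattern on $W$ according to $\pi(\cdot\mid\sigma_W)$.

*Proof.* Take two inputs that agree on $J^\ell$, and apply Proposition 3 $k$ times. Disagreements stay at distance at least $\ell-kR$ from $J$, so all cells near them are active. Their expected number thus falls by a factor of at least $4$ at each step. The outputs of $E_J$ differ with probability at most $N4^{-k}=\delta_n$.

We may therefore replace the density of $\alpha$ by its conditional expectation given $\sigma_{J^\ell}$. The density $h$ of $\alpha E_J$ then depends only on the spins in $J^{2\ell}$.

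Let $P'_s$ update only the sites of $J^{3\ell-1}$. Then $P'_sh$ depends only on $\sigma_W$. Run both dynamics from the same $X_0\sim\pi$, and let $\mathcal B$ be the exceptional event in the locality principle. Given the clocks, both final states $X_s,X'_s$ have law $\pi$. Hence
$$\|P_sh-P'_sh\|_1\le\mathbb E\big[(h(X_s)+h(X'_s))\mathbf 1_{\mathcal B}\big]=2\mathbb P(\mathcal B)=\delta_n.$$
So $\nu$ is within $\delta_n$ of a measure whose density depends only on $\sigma_W$. This implies the claim. ∎

For an initial state $x$ and a time $t$, put
$$\nu_{J,s}=P_t(x,\cdot)E_JP_s.$$
Call two blocks adjacent if their distance is at most $10\ell$. Let $K_1,K_2,\dots$ be the resulting clusters of $J$, and define
$$W_i=K_i^{3\ell},\qquad h_i=h_{x,K_i^{5\ell}},\qquad g_i=E_{K_i}^*P_th_i,\qquad\hat g_i=\pi[P_sg_i\mid\sigma_{W_i}].$$

**Lemma 8.** Suppose that $a\ge4$, that $|K_i^{5\ell}|\le a$ for all $i$, and that $t\ge C_0\log a$. Then:

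- (a) $\hat g_i\le C$ and $\|\hat g_i-P_sg_i\|_2=\delta_n$.
- (b) $\|\nu_{J,s}-\pi\|=\big\|\bigotimes_i\hat g_i\pi_{W_i}-\bigotimes_i\pi_{W_i}\big\|+\delta_n$.
- (c) $H(\nu_{J,s})=\sum_i\operatorname{Ent}\hat g_i+\delta_n$.

*Proof.* (a) By (5), both $P_sg_i$ and $\hat g_i$ have $L^a$ norm at most $C$. The atoms of $\pi_{W_i}$ have mass at least $e^{-Ca}$, so $\hat g_i\le C$. Lemma 7, applied to $K_i$, gives $\|\hat g_i-P_sg_i\|_1=\delta_n$. Interpolating with the $L^4$ bound gives the $L^2$ bound.

(b) Write $\nu=\nu_{J,s}$ and $W=\bigcup_iW_i$. The sets $W_i$ are more than $4\ell$ apart. By locality, the outputs on them are independent up to an error $\delta_n$. Again by locality, the law on $W_i$ changes by $\delta_n$ if we start from $h_i\pi$ instead of $x$ and replace $J$ by $K_i$. Thus
$$\nu_W\approx\bigotimes_i\hat g_i\pi_{W_i}.$$
By (7), $\pi_W\approx\bigotimes_i\pi_{W_i}$. Finally, Lemma 7 gives $\|\nu-\pi\|=\|\nu_W-\pi_W\|+\delta_n$.

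(c) By Lemma 7 and (6), $H(\nu)$ is within $\delta_n$ of the entropy of $\bigotimes_i\hat g_i\pi_{W_i}$ relative to $\pi_W$. By the chain rule, that entropy equals
$$\sum_i\operatorname{Ent}\hat g_i+\sum_i\mathbb E\int\hat g_i\log\frac{\pi_{W_i}}{\pi'_i}\,d\pi_{W_i}.$$
Here $\pi'_i$ is the $\pi$-conditional law on $W_i$ given the patterns on $W_1,\dots,W_{i-1}$, and $\mathbb E$ averages over these patterns.

By (7), $\pi'_i\approx\pi_{W_i}$ uniformly in the patterns. For $y,z\in[e^{-CN},1]$ we have $y|\log(y/z)|\le(CN+1)|y-z|$. Together with $\hat g_i\le C$, this makes the second sum $\delta_n$. ∎

Since $\hat g_i\le C$, the following quantities are comparable up to constant factors:
$$\operatorname{Ent}\hat g_i\asymp\operatorname{Var}\hat g_i\asymp1-\pi\big(\sqrt{\hat g_i}\big).\tag{8}$$

## 5. Interpolation, window and location

Call $J$ *sparse* if each of its clusters has at most $k$ blocks. Put $a_*=\ell^{2d}$ and $t_*=C_0\log a_*=O(\log\log n)$. For $t\ge t_*$ and large $n$, Lemma 8 applies to every sparse $J$ with $a=a_*$.

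**Proposition 9.** There is a constant $s_0$ such that, for every $x$ and every $t\in[t_*,\log^2n]$,
$$H\big(P_{t+s_0}(x,\cdot)\big)\le\max_{J\text{ sparse}}H(\nu_{J,0})+\delta_n.$$

*Proof.* Put $F(J,s)=H(\nu_{J,s})$, and let $h$ be the density of $\nu_{J,s}$.

Fix a block $B\in J$ and put $Q=B^\ell$. By locality, the marginals of $\nu_{J,s}$ and $\nu_{J\setminus B,s}$ on $V\setminus Q$ are within $\delta_n$. Taking a marginal decreases relative entropy. So (6) and the chain rule give
$$F(J\setminus B,s)\ge H\big((\nu_{J,s})_{V\setminus Q}\big)-\delta_n=F(J,s)-\pi[\operatorname{Ent}_Qh]-\delta_n.$$

Apply Proposition 6 with $r=\ell$. To estimate $\pi(hb_Q)=\nu_{J,s}(b_Q)$, locality lets us start from $h_{x,B^{5\ell}}\pi$ instead of $x$. By (5), the resulting final density has $L^2$ norm at most $C$. Hence $\pi(hb_Q)\le C\pi(b_Q)^{1/2}+\delta_n=\delta_n$. We conclude that
$$F(J,s)-F(J\setminus B,s)\le C\mathcal E_{B^{2\ell}}(\sqrt h)+\delta_n.$$

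The sets $B^{2\ell}$ have bounded overlap. Also, the entropy production satisfies $-\partial_sF(J,s)\ge c\,\mathcal E_V(\sqrt h)$ for $s>0$. So for a constant $C_1$,
$$\sum_{B\in J}\big[F(J,s)-F(J\setminus B,s)\big]\le-C_1\partial_sF(J,s)+\delta_n.\tag{9}$$

Let $J_\theta$ contain each block independently with probability $\theta$, and put $f(\theta,s)=\mathbb EF(J_\theta,s)$. By Russo's formula, the expectation of the left side of (9) is $\theta\,\partial_\theta f$. Hence
$$\theta\,\partial_\theta f+C_1\partial_sf\le\delta_n.$$
Fix $\theta_0\in(0,1)$ and put $s_0=C_1\log(1/\theta_0)$. Integrating along $\theta(s)=\theta_0e^{s/C_1}$ gives
$$H\big(P_{t+s_0}(x,\cdot)\big)=f(1,s_0)\le f(\theta_0,0)+\delta_n.$$

The adjacency graph of the blocks has bounded degree. For a small constant $\theta_0=\theta_0(d)$, counting connected sets shows that $J_{\theta_0}$ fails to be sparse with probability at most $Ne^{-k}$. Since $F\le CN$, the proposition follows. ∎

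**Proof of the first assertion of Theorem 2.** Take $t=\max\{t_x(1-\varepsilon),t_*\}$, which is $O(\log n)$ by (4). Since $E_J$ preserves $\pi$, we have $\|\nu_{J,0}-\pi\|\le1-\varepsilon$ for every $J$.

Hellinger affinity is multiplicative and is at least one minus total variation. So for sparse $J$, Lemma 8(b) with $s=0$ gives
$$\prod_i\pi\big(\sqrt{\hat g_i}\big)\ge\varepsilon/2.$$
By (8) and Lemma 8(c), $H(\nu_{J,0})\le C\log(2/\varepsilon)$. Proposition 9 gives a bound of the same form for $H(P_{t+s_0}(x,\cdot))$. By (4) and Pinsker's inequality, the distance is at most $\varepsilon$ after a further time $C\log(1/\varepsilon)$. ∎

Let $\lambda_n$ be the spectral gap on the torus.

**Lemma 10.** We have $0<\lambda<\infty$ and $\lambda_n\ge\lambda-o(1)$. On the torus, for every $x$ and $u\in[t_*+s_0,\log^2n]$,
$$H(P_u(x,\cdot))\le(\log n)^CNe^{-2\lambda u}+\delta_n.\tag{10}$$

*Proof.* Suppose $f$ depends on a set of diameter at most $(\log n)^C$, and $\|f\|_\infty\le\exp((\log n)^C)$. Regard $f$ also as a function of spins on $\mathbb Z^d$. By the bound on sequences of rings, $P_tf$ and $P_t^\infty f$ are uniformly within $e^{-cn}$ of the same function of the spins in a cube of radius $n/5$. Then (W) gives
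$$\operatorname{Var}_\pi(P_tf)=\operatorname{Var}_{\pi^\infty}(P_t^\infty f)+\delta_n.\tag{11}$$
Local functions are dense in $L^2(\pi^\infty)$, so (11) and the uniform gap give $\lambda>0$. Also $\lambda<\infty$, because $\pi^\infty$ is not a point mass.

Let $J$ be sparse and $s=0$. Applying (11) to $h_i$ at the times $t$ and $t_*$, and then (5), we get
$$\operatorname{Ent}\hat g_i\le\operatorname{Var}\hat g_i\le\operatorname{Var}_\pi(P_th_i)\le Ce^{-2\lambda(t-t_*)}+\delta_n.$$
Lemma 8(c) and Proposition 9 now give (10).

Finally, $\frac12e^{-\lambda_nu}\le\Delta_n(u)$. Taking $u=A\log n$ in (10) and using Pinsker's inequality gives $\lambda_n\ge\lambda-\frac d{2A}-o(1)$. Here $A$ is arbitrarily large. ∎

Put $\tau_n=\frac1{2\lambda}\log N$. The next lemma completes the proof of Theorem 2.

**Lemma 11.** On the torus or the cube, $\Delta_n(\theta\tau_n)\to1$ for every fixed $\theta\in(0,1)$.

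*Proof.* Choose $\lambda'\in(\lambda,\lambda/\theta)$. By density and the spectral theorem, there is a local function $f$ with $\pi^\infty(f)=0$, $|f|\le1$ and $\|P_t^\infty f\|_2\ge ce^{-\lambda't}$ for all $t$. Put $t=\theta\tau_n$. After possibly changing the sign of $f$, some admissible $y$ satisfies $P_t^\infty f(y)\ge ce^{-\lambda't}$.

Choose $j\ge cN/\ell^d$ sites at distance at least $5\ell$ from each other and from any boundary. By (H1), some admissible $x$ agrees with a translate of $y$ on the ball of radius $\ell$ around each site. Let $\bar f$ be the average of the corresponding translates of $f$.

Under $P_t(x,\cdot)$, locality shows that $\bar f$ has mean at least $ce^{-\lambda't}-\delta_n$ and variance at most $1/j+\delta_n$. Under $\pi$, (W) and (7) show that it has mean $\delta_n$ and variance at most $1/j+\delta_n$. Since $je^{-2\lambda't}\to\infty$, Chebyshev's inequality separates the two laws. ∎

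## 6. The limit profile

**Lemma 12.** Consider a triangular array of independent centred variables $\xi_i\ge-1$ with $\sum_i\mathbb E|\xi_i|^3\to0$. Put $v=\sum_i\mathbb E\xi_i^2$. Then
$$\mathbb E\Big(1-\prod_i(1+\xi_i)\Big)_+=\operatorname{erf}\big(\sqrt{v/8}\big)+o(1).$$

*Proof.* Pass to a subsequence along which $v\to v_\infty\in[0,\infty]$.

Suppose $v_\infty<\infty$. Then $\sum|\xi_i|^3\to0$ in probability, and truncation at $|\xi_i|=1$ shows that $\sum\xi_i^2\to v_\infty$ in probability. Lyapunov's theorem and a Taylor expansion give $\sum\log(1+\xi_i)\Rightarrow Y\sim N(-v_\infty/2,v_\infty)$. The claim follows because $\mathbb E(1-e^Y)_+=\operatorname{erf}(\sqrt{v_\infty/8})$.

Suppose $v_\infty=\infty$. The inequality $\sqrt{1+z}\le1+\frac z2-\frac{z^2}8+\frac{z^3}{16}$ gives $\mathbb E\prod\sqrt{1+\xi_i}\to0$. So the product tends to $0$ in probability, and both sides tend to $1$. ∎

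**Proof of Theorem 1.** Fix $\gamma\in(0,1)$ so small that, with $\kappa=\gamma/(2d)$,
$$\frac{1-\kappa}2-\lambda C_0\gamma>\frac25.\tag{12}$$
Put $u_0=(1-\kappa)\tau_n$. All estimates below are uniform in the initial state $x$.

*Step 1: erasing thin walls changes the law very little.* By (10),
$$H(P_{u_0-1}(x,\cdot))\le(\log n)^CN^\kappa=(\log n)^Cn^{\gamma/2}.\tag{13}$$
Integrating the entropy production, we find $t=t(x)\in[u_0-1,u_0]$ such that the density $h$ of $P_t(x,\cdot)$ satisfies $\mathcal E_V(\sqrt h)\le(\log n)^Cn^{\gamma/2}$.

Put $b=\lfloor n^\gamma/\ell\rfloor$ and index the blocks by their grid coordinates. For a residue $j$, let the *walls* be the blocks having some coordinate congruent to one of $j,\dots,j+10$ modulo $b$. Let $J$ be the remaining blocks.

Each site is within distance $R$ of the walls for a bounded number of residues. So for some $j$,
$$\mathcal E_{(V\setminus J)^R}(\sqrt h)\le C\mathcal E_V(\sqrt h)/b\le n^{-\gamma/3}.$$
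Apply Lemma 4 and the triangle inequality over the $k$ factors of $E_J$, using that Markov kernels contract total variation. This gives
$$\|P_{t+s}(x,\cdot)-\nu_{J,s}\|\le Ckn^{-\gamma/6}=o(1)\qquad\text{for all }s.\tag{14}$$

*Step 2: Gaussian approximation.* No cluster of $J$ crosses a wall that is eleven blocks thick. So all clusters have diameter $O(n^\gamma)$. By (12), Lemma 8 applies with $a=CN^\gamma$.

Use (5) for a time $C_0\log a$, then the spectral gap, and finally (4) with exponent $4$ for a bounded time. Together with (12) and $\lambda_n\ge\lambda-o(1)$, this gives
$$\|\hat g_i-1\|_3\le\|P_th_i-1\|_4\le Ce^{-\lambda_n(t-C_0\log a)}\le N^{-2/5}.$$
Hence $\sum_i\|\hat g_i-1\|_3^3\le N^{-1/5}$. Define
$$v_x(u)=\sum_i\operatorname{Var}_\pi(P_{u-t}g_i),\qquad u\ge t.$$
Combine (14), Lemma 8(a,b), and Lemma 12 with $\xi_i=\hat g_i-1$ under $\bigotimes_i\pi_{W_i}$. We obtain
$$\|P_u(x,\cdot)-\pi\|=\operatorname{erf}\big(\sqrt{v_x(u)/8}\big)+o(1),$$
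uniformly in $x$ and in $u\in[u_0,\log^2n]$. With $\varphi(u)=\log\max_xv_x(u)$, this becomes
$$\Delta_n(u)=\operatorname{erf}\big(e^{\varphi(u)/2}/\sqrt8\big)+o(1).\tag{15}$$

*Step 3: the decay rate inside the window.* By the spectral theorem, each $v_x$ is a nonnegative combination of exponentials with decay rates at least $2\lambda_n$. By (15) and Lemma 11, not all $v_x$ vanish. So $\varphi$ is finite and convex on $[u_0,\infty)$, and all its slopes are at most $-2\lambda_n\le-2\lambda+o(1)$.

By Lemma 8(a,c), (8) and data processing,
$$v_x(u_0)\le v_x(t)\le CH(\nu_{J,0})+\delta_n\le CH(P_t(x,\cdot))+\delta_n.$$
So (13) gives
$$\varphi(u_0)\le2\lambda\kappa\tau_n+O(\log\log n).\tag{16}$$

By (15) and Lemma 11, $\varphi(\theta\tau_n)\to\infty$ for every $\theta\in[1-\kappa,1)$. Let $t_n$ be the unique zero of $\varphi$. Then $t_n\ge(1-o(1))\tau_n$. The upper bound on the slopes and (16) give $t_n\le(1+o(1))\tau_n$.

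Fix $A>0$. Since $\varphi(t_n-A)\ge0$, convexity shows that every slope of $\varphi$ to the right of $t_n-A$ is at least
$$\frac{\varphi(t_n-A)-\varphi(u_0)}{t_n-A-u_0}\ge-\frac{2\lambda\kappa\tau_n+O(\log\log n)}{(\kappa-o(1))\tau_n}=-2\lambda-o(1).$$
Thus all slopes on $[t_n-A,t_n+A]$ equal $-2\lambda+o(1)$. Hence $\varphi(t_n+s)\to-2\lambda s$ for every fixed $s$. Substituting this in (15) proves the theorem. ∎

**Examples.** Case (B) includes proper $q$-colourings of $\mathbb Z^2$ for $q\ge6$ [AMMV, GJMP] and of $\mathbb Z^3$ for $q\ge10$ [GMP]. By [MOS], it also includes every two-dimensional system above with positive weights and exponential weak spatial mixing.
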